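\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage[leqno]{amsmath}
\usepackage{amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bx}{\mathbf x}
\newcommand{\sh}{\mathsf h}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sd}{\mathsf d}
\newcommand{\sfs}{\mathsf s}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Rectifiability of the singular sets of instantons and coupled vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
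\maketitle

\begin{abstract}
A sequence of anti-self-dual instantons on an $n$-manifold converges to a singular connection together with a blow-up locus of codimension four. We prove that both are smooth outside a closed, countably $(n-6)$-rectifiable set. No integrability is assumed. The theorem applies to $G_2$- and $Spin(7)$-instantons, and to Hermitian-Yang-Mills connections and coupled vortices on almost Hermitian manifolds. In dimension six the singular set is countable.
\end{abstract}

\section{Introduction}

Uhlenbeck's theorems \cite{U1,U2} compactify the moduli space of instantons on a four-manifold by adding smooth connections paired with finite sets of points. In higher dimensions the energy concentrates along a set of codimension four, and the limiting connection can have non-removable singularities. On K\"ahler manifolds both phenomena are understood. Tian \cite{T} proved that the blow-up locus is a holomorphic cycle. Tian and Yang \cite{TY}, in compactifying the moduli spaces of vortices, proved that the non-removable singularities form a subvariety of complex codimension at least three. Their argument rests on the extension theorem of Bando and Siu \cite{BS}, and hence on holomorphic sections. These are not available for the equations from which Donaldson and Thomas \cite{DT} proposed to obtain new invariants. The purpose of this paper is to find the structure of the singular set without them.

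Let $X$ be an oriented Riemannian manifold of dimension $n\ge6$, and let $\Omega$ be a smooth $(n-4)$-form, not necessarily closed. A unitary connection is an {\em $\Omega$-instanton} if
$$ *(\Omega\wedge F_A)=-F_A. $$
Let $A_j$ be smooth $\Omega$-instantons of fixed rank with locally uniformly bounded energy. A subsequence converges, modulo gauge, to an $\Omega$-instanton $A$ outside the closed set $S$ on which the energy concentrates \cite{Na,T,CW}. We call $z\in S$ {\em regular} if, near $z$, the set $S$ is a smooth $(n-4)$-dimensional submanifold and the bundle with its connection $A$ extends smoothly across $S$. The remaining points of $S$ form a closed set $\Sigma$, the {\em singular set}. Our main result is the following.

\begin{theorem}\label{main}
The singular set $\Sigma$ is contained in a countable union of compact $(n-6)$-rectifiable sets of finite $\cH^{n-6}$ measure.
\end{theorem}

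Taking for $\Omega$ the form which defines the structure, we obtain

\begin{theorem}\label{special}
For any $Spin(7)$-structure, the singular set of a limit of instantons with bounded energy is countably $2$-rectifiable. For any $G_2$-structure it is countably $1$-rectifiable. On an almost Hermitian six-manifold it is countable.
\end{theorem}

Now let $(M,J,\omega)$ be an almost Hermitian manifold. For constants $\tau>\tau'$, a {\em coupled vortex} consists of unitary connections $A_1,A_2$ with curvature of type $(1,1)$ and a homomorphism $\phi:E_2\to E_1$ such that
$$ \bar\partial\phi=0,\qquad \Lambda F_{A_1}-\tfrac i2\phi\phi^*+\tfrac i2\tau=0,\qquad \Lambda F_{A_2}+\tfrac i2\phi^*\phi+\tfrac i2\tau'=0. $$
Dimensional reduction gives a non-integrable counterpart of \cite[Theorem 1.5]{TY}.

\begin{theorem}\label{vortex}
Let $\dim_\R M\ge6$. A sequence of coupled vortices with locally bounded Yang-Mills-Higgs energy subconverges outside a closed set $S'$. There is a closed, countably $(\dim_\R M-6)$-rectifiable set outside which the limit extends smoothly and $S'$ is a smooth submanifold of codimension four.
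\end{theorem}

Tian conjectured that the singular set of an $\Omega$-instanton has Hausdorff codimension at least six \cite[\S5.3]{T}. Theorem \ref{main} contains this conjecture for limits of smooth instantons, the form in which it is stated in \cite[\S VIII.4]{R}. Outside the integrable case, the general result in the literature is that the singular set of $A$ has zero $\cH^{n-4}$ measure \cite{T,TT}. The dimension $n-6$ is optimal, as products with point singularities on K\"ahler threefolds show. For stationary harmonic maps, by contrast, the analogous measure-zero statement cannot be improved to a bound on dimension \cite{JLY}.

The difficulty lies at points whose tangent cone is a flat connection with energy concentrated on a plane. The stratification by tangent cones does not distinguish these from regular points. They play the part of the branch points of area-minimizing currents, for which the dimension bound is due to Almgren \cite{A} (see also \cite{DS}), and rectifiability to De Lellis, Minter and Skorobogatova \cite{DMS} and to Krummel and Wickramasekera \cite{KW}. We borrow several ideas from that theory: the frequency function and its smoothed version \cite{A,DS}, the treatment of lower order terms in \cite{GL}, the separation of points by their rate of decay to a plane \cite{KW}, a Weiss type identity \cite{W}, and the Reifenberg method of \cite{NV,DMSV}. Approximation by fitted minimal graphs appears for stationary varifolds in \cite{BDF}; see also \cite{O} for the singular sets of such varifolds.

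Our proof does not analyze individual bubbles or construct a center manifold. We compare $A$ with a smooth submanifold and a smooth background connection. Stokes' formula for a relative Chern-Weil current shows that certain second moments of the curvature behave like those of a harmonic spinor, up to an error of higher order. When the error becomes significant, we refit the submanifold and the background.

Two questions are left open. We do not prove that $\cH^{n-6}(\Sigma)$ is locally finite, and we do not treat Yang-Mills connections which are not instantons.

Section 2 contains the basic identities. Section 3 contains the refitting procedure, and Section 4 a unique continuation theorem. Sections 5 and 6 treat the points with and without power decay to a plane. The theorems are proved in Section 7.

\section{Limits of instantons}

Put $m=n-4$ and $\cP\omega=\omega+*(\Omega\wedge\omega)$. Everything is local. Constants may depend on the rank and on local bounds for the geometry and the energy, and $\lesssim$ denotes inequality up to such a constant.

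After passing to a subsequence, the semidefinite matrices of measures $\langle F_{A_j,pq},F_{A_j,rs}\rangle dv$ converge. The part of the limit carried by $S$ can be written as $\langle\Phi_{pq},\Phi_{rs}\rangle d\mu_S$, where $\Phi$ is a $2$-form with values in a Euclidean space and $\cP\Phi=0$. We let $F$ equal $F_A$ off $S$ and $\Phi$ on $S$, and integrate quadratic expressions in $F$ against $dv+d\mu_S$. Write $T_\omega=-\langle\omega\wedge\omega\rangle$. Then $T_F$ is a closed current, being the limit of $\tr(F_{A_j}\wedge F_{A_j})$.

We use the following consequences of monotonicity and $\e$-regularity (\cite{Na,T}, and \cite[\S\S2--3]{CW} when $d\Omega\ne0$). The set $S$ has locally finite $\cH^m$ measure. The ratio $r^{-m}\int_{B_r(z)}|F|^2$ is bounded above, and is bounded below if $z\in S$. If it is small, then $B_{r/4}(z)$ misses $S$, and there $r^2|F|$ is bounded by a constant times its square root. In that case $A$ has a local gauge with scale-invariant bounds on all derivatives.

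If $\cP\omega=0$, then for a vector $V$ and a covector $\xi$,
\begin{equation}\label{alg}
T_\omega\wedge\Omega=|\omega|^2dv,\qquad
T_\omega\wedge\iota_V(\xi\wedge\Omega)=2\langle\iota_V\omega,\iota_{\xi^\sharp}\omega\rangle dv.
\end{equation}
The second identity follows by contracting $T_\omega\wedge\xi\wedge\Omega=0$ with $V$. For general $\omega$ it holds with error $O(|\iota_V\omega||\xi||\cP\omega|)$.

By the {\em chart} $(z,r)$ we mean normal coordinates at $z$, rescaled together with the metric and $\Omega$ so that $B_r(z)$ becomes $B_1$. Let $\bx$ be the position vector. Freeze the metric and $\Omega$ at the origin, and apply Stokes' formula to $\phi\,\iota_V\Omega$, where $V$ is an affine vector field and $\phi$ has compact support. This gives
\begin{equation}\label{stokes}
\int (V\phi)|F|^2+\int\phi\,T_F\wedge L_V\Omega=2\int\langle\iota_VF,\iota_{\nabla\phi}F\rangle+O(r\|\phi\|_{C^1}).
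\end{equation}

Split $\R^n=P\times\R^4$ with coordinates $(x,y)$, and put $Y=y^a\partial/\partial y^a$. Write $\Omega=\sum\Omega_k$, where $\Omega_k$ has degree $k$ in $dy$, and orient $P$ so that $\Omega(P)\ge0$. Write $\omega=\omega^++\omega^-+\omega'$, where $\omega^\pm$ are the self-dual and anti-self-dual parts of the $dy\wedge dy$ component. The $dy\wedge dy$ component of $\cP\omega$ is $(1+\Omega(P))\omega^++(1-\Omega(P))\omega^-+O(|\omega'|)$. Hence
\begin{equation}\label{plane}
|\omega^+|\lesssim|\omega'|+|\cP\omega|,\quad |\iota_Y\omega^-|^2=\tfrac12|y|^2|\omega^-|^2,\quad T_\omega\wedge dx=(|\omega^-|^2-|\omega^+|^2)dv.
\end{equation}
If $\cP\omega=0$, summing (\ref{alg}) over the coordinates $x^i$ gives
\begin{equation}\label{trace}
T_\omega\wedge\textstyle\sum k\Omega_k=2\sum_i|\iota_i\omega|^2dv.
\end{equation}
The product of $T_\omega$ with a unit $m$-form of positive $dy$-degree is $O(|\omega||\omega'|)$. Moreover, for $|I|\ge3$ we can write $dy^I=d\vartheta_I$, where $\vartheta_I$ has linear coefficients and
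\begin{equation}\label{prim}
|T_\omega\wedge\vartheta_I\wedge dx^J|\lesssim|y||\omega'|(|\omega'|+|\omega^+|).
\end{equation}
For $|I|=4$ any such primitive works. For $|I|=3$ we take a self-dual one, as in $dy^{123}=d(y^1(dy^{23}+dy^{14}))$.

A {\em frame} is a unitary trivialization $\gamma$ of class $W^{1,2}_{loc}$ off $S$, in which the connection matrix $A^\gamma$ is square integrable. Given a frame and a smooth connection matrix $\Gamma$, put
$$ a=A^\gamma-\Gamma,\qquad f=F^\gamma-F_\Gamma\ \text{ off }S,\qquad f=F\ \text{ on }S. $$
Since $S$ has zero $W^{1,2}$-capacity, $F_A^\gamma-F_\Gamma=d_\Gamma a+a\wedge a$ as distributions. Therefore
\begin{equation}\label{hatT}
\hat T=T_f+2\tr(a\wedge a\wedge F_\Gamma)=T_F-\tr(F_\Gamma\wedge F_\Gamma)-2d\tr(a\wedge F_\Gamma)
\end{equation}
is closed.

\begin{lemma}\label{radial}
In a tube $|y|\le\rho$ whose boundary misses $S$, extend a smooth frame inwards from $|y|=\rho$ by the condition $\iota_Ya=0$. Then the extension is a frame, and on almost every fibre
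$$ \int|a|^2dy\lesssim\int|\iota_Yf|^2dy+\rho^4\sup_{|y|=\rho}|a|^2. $$
\end{lemma}
\begin{proof}
The extension is defined off the radial shadow of $S$ and the set $y=0$. This is a closed set of finite $\cH^{n-3}$ measure, and so has zero capacity. In a radial gauge for $\Gamma$ we have $L_Ya=\iota_Yf$. Along each ray, $r|a|(r)\le\rho|a|(\rho)+\int_r^\rho|\iota_Yf|$. Now use Hardy's inequality $\int_0^\rho(\int_r^\rho g)^2r\,dr\le\int_0^\rho g^2r^3dr$.
\end{proof}

Finally, fix a smooth radial function $\varphi$ which vanishes outside $B_1$ and satisfies $\nabla\varphi=-\psi\bx$, with $\psi$ smooth and positive in $B_1$. For $z\in S$, we define in the chart $(z,e^{-t})$
$$ h_P(z,t)=\tfrac12\int\psi\,\dist(\cdot,P)^2|F|^2,\qquad h(z,t)=\min_Ph_P(z,t), $$
the minimum being over $m$-planes through the origin. After scaling the metric, we may assume that these are defined for all $t\ge0$.

\section{Models and their improvement}

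Let $\delta=1/(64n)$. Let $\theta=1/K$, where the integer $K$ is as large as we please in terms of $n$. Given a small $\e>0$, put
$$ \rho=\e^{8\delta},\qquad \eta=\e^{\theta^3}. $$
We write $U\preceq U'$ if $U\le C\e^{-C'\theta}U'$, where $C'$ depends only on $n$. The symbols $\|\cdot\|_l$ and $\|\cdot\|_-$ denote a $C^l$ norm and a negative Sobolev norm, with large orders bounded in terms of $n$. Powers of $\eta^{-1}$ of such order are $\preceq1$, so we may shrink domains by a fraction of $\eta$ without comment.

Work in a chart centered at a point of $S$. A {\em model} on $B_R$ consists of the graph $M$ of a smooth map $u$ from the $R$-disc of an $m$-plane to its complement, a smooth connection matrix $\Gamma$, and a frame $\gamma$. It has {\em size} $\kappa$ if the $C^5$ norms of $u$ and $\Gamma$, and the $C^{K+5}$ distances of the metric and $\Omega$ from their values at the origin, are at most $\kappa$. We always assume that $\kappa$ is at most a small constant $\kappa_0$. Let $d_M$ be the distance to $M$, and define $f'$ in the coordinates $(x,y)$ which flatten the graph by vertical translation. The {\em excess} on a ball $B$ of radius $s$ is
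$$ \cE(B)=\int_B d_M^2|f|^2+s^2|f'|^2+|a|^2+s^2|d^*\Gamma|^2. $$
The model has {\em precision} $\e$ if $\cE(B_R)\le\e$ and $u,\Gamma$ have $C^K$ norm at most $\e^{-\theta}$.

\begin{lemma}\label{planar}
If $h(z,t-3)$ is small and $t$ is large, then a minimizing plane, with $\Gamma=0$, gives a model on the unit ball of the chart $(z,e^{-t})$. It has size $O(e^{-t})$ and precision $C(h(z,t-3)+e^{-t})$.
\end{lemma}
\begin{proof}
Take $V=Y$ and $\phi=\chi_1(x)^2\chi_2(y)^2$ in (\ref{stokes}), with cutoff functions $\chi_i$, and use (\ref{trace}). This bounds $\int|F'|^2$ by $\int|y|^2|F|^2+O(e^{-t})$ on a larger set. On $\{|x|\le2,\ |y|=2\}$ we have $|F|^2\lesssim h(z,t-3)$. A small-curvature gauge on $S^3$ \cite{U1}, extended by parallel transport in $x$, gives the same bound for $|A^\gamma|^2$ there. Apply Lemma \ref{radial}.
\end{proof}

We use two first order operators. For connections, $\cN(\Gamma)=(\cP F_\Gamma,d^*\Gamma)$. For graphs, $\cN(u)$ is the collection of the pullbacks to the $x$-plane of the $m$-forms
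$$ \Psi_{pq}=dx^p\wedge\iota_{\nabla x^q}\Omega-dx^q\wedge\iota_{\nabla x^p}\Omega\qquad(1\le p,q\le n), $$
where $x^p$ runs over all coordinates of the chart. By (\ref{alg}), $T_\omega\wedge\Psi_{pq}=0$ if $\cP\omega=0$. In Fermi coordinates of $M$, the coefficients of $\Omega_1$ along $M$ are linear combinations of the components of $\cN(u)$.

Let $\cD$ be the linearization at $0$ with frozen coefficients. For connections its symbol is injective, because $\langle\cP(\xi\wedge v),\xi\wedge v\rangle=|\xi\wedge v|^2$. For graphs, the component of the symbol belonging to the pair $(\xi,v)$ is $-|\xi|^2|v|^2\Omega(P)$. So it is injective if $\Omega(P)\ne0$.

Given a model, let $\pi$ be the nearest point projection to $M$, and let $\chi$ be a cutoff equal to $1$ for $d_M\le\rho$ and to $0$ for $d_M\ge2\rho$. Let $Y$ be the radial field of the Fermi coordinates. For a $1$-form $\alpha$ on $M$, let $\hat\alpha$ be the vector field dual to $\pi^*\alpha$. We define a semidefinite quadratic form with values in measures on $M$, the {\em Gram measure}, by
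\begin{align*}
G(\lambda,\alpha)&=\pi_*\big(\chi|\iota_{\hat\alpha-\lambda Y}f|^2\big)+\lambda^2\e^{1+4\delta}\vol_M\\
&=\lambda^2H+2\lambda\,b(\alpha)+\sigma(\alpha,\alpha).
\end{align*}
Put $I=(H(H+\tr\sigma))^{1/2}$. The entries $H,b,\sigma$ should be compared with $|s|^2$, $\langle s,ds\rangle$, $\langle ds,ds\rangle$ for a harmonic spinor $s$.

\begin{proposition}\label{key}
Let $\e$ be small and $\sqrt\eta\le R\le1$. A model $(u,\Gamma,\gamma)$ on $B_R$ of size $\kappa$ and precision $\e$ can be replaced by a model $(u_1,\Gamma_1,\gamma_1)$ on $B_{R-\eta}$, of size $\kappa_1=\kappa+\e^\delta$ and excess $\preceq\e$, with the following properties. Test functions and vector fields are supported in $B_{R-2\eta}$.

\smallskip\noindent
(1) $\|u_1-u\|_l+\|\Gamma_1-\Gamma\|_l\preceq\sqrt\e$, and $\|\cN(u_1)\|_l+\|\cN(\Gamma_1)\|_l\preceq\e$ inside $B_{R-\eta}$. The $C^K$ norms are at most $\e^{-\theta(1+\delta)}$. If $R=1$, they are at most $C$ on $B_{1/2}$.

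\smallskip\noindent
(2) Where $d_M>\rho$, there are no points of $S$, the frame is smooth, and $|a|+|f|\le\e^{3/4}$.

\smallskip\noindent
(3) $\Omega|_M\ge c\vol_M$. There is a constant $q\in[c,C]$ such that
$$ \Big|\int\phi|f|^2-q\int_M\phi\,\Omega\Big|\preceq\sqrt\e\|\phi\|_l,\qquad \Big|\int\phi|f|^2\Big|\preceq\e\|\phi\|_l\ \text{ if }\phi|_M=0. $$
(4) For functions $\phi$ and vector fields $W$ on $M$, up to an error of $\e^{1+7\delta}$ times their $C^2$ norm,
\begin{align}
\Big|\int H\dv W+2b(W)\Big|&\lesssim\kappa_1\int|W|H,\label{R1}\\
\Big|\int\phi\tr\sigma+b(d\phi)\Big|&\lesssim\kappa_1\int|\phi|I,\label{R2}\\
\Big|\int\tr\sigma\dv W-2\langle\sigma,\nabla W\rangle\Big|&\lesssim\kappa_1\int|W|\tr\sigma+(|W|+|\nabla W|)I.\label{R3}
\end{align}
For every unit $1$-form $e$, up to a measure of mass $\e^{1+7\delta}$,
\begin{equation}\label{R4}
\sigma(e,e)\lesssim\tr\sigma-\sigma(e,e)+\kappa_1H.
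\end{equation}
(5) $H(\phi)=\frac12\int\phi\,d_M^2|f|^2+O(\e^{1+3\delta}\|\phi\|_{C^1})$. If $\sqrt\eta\le s\le s'-3\eta$ and $s'\le R-2\eta$, then $\cE(B_s)\lesssim(s'/(s'-s))^2H(B_{s'})$.

\smallskip\noindent
(6) Consider any other model, marked with tildes, on a ball $B_s(z')\subset B_{R-2\eta}$ with $s\ge\sqrt\eta$. Assume that its $C^K$ norms in our chart are at most $\e^{-3\theta}$, and let $\tilde\cE$ be its excess. Then
$$ H(B_{s-\eta}(z'))\le C\tilde\cE+\e^{1+3\delta}. $$
If $\tilde\cE\le\e^{1-\delta}$ and $\phi\ge0$ is supported in $B_{s-\eta}(z')$, then
$$ H(\phi)\le\tfrac12\int\phi\,d_{\tilde M}^2|\tilde f|^2+\e^{1+3\delta}\|\phi\|_l. $$
\end{proposition}

We repeatedly use interpolation. A smooth expression in the data of these models has $C^{K-5}$ norm at most $C\e^{-C'}$, with $C'$ depending only on $n$, and its $\|\cdot\|_l$ norm is $\preceq1$. So if it is $\preceq\lambda$ in $\|\cdot\|_-$, where $\lambda\ge\e$, then it is $\preceq\lambda$ in $\|\cdot\|_l$. We need two lemmas.

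\begin{lemma}\label{correct}
Let $w$ be $\Gamma$ or $u$; in the second case assume $\Omega(P)\ge c$. Let $\cL$ be the linearization of $\cN$ at $w$. Suppose that a distribution $v$ satisfies $\|v\|_-\preceq\sqrt\e$ and $\|\cN(w)+\cL v\|_-\preceq\e$. Then there is $w_1$ as in (1), with $\|w_1-w-v\|_-\preceq\e$ on a slightly smaller domain.
\end{lemma}
\begin{proof}
By interpolation $\|\cN(w)\|_l\preceq\sqrt\e$. The coefficients of $\cL-\cD$ are $O(\kappa)$. Cutting them off, we extend $\cD^*\cL$ to a coercive operator on $H^1_0(B_2)$. Its inverse gains two derivatives in the interior, with bounds $\preceq1$ in Sobolev spaces of bounded order.

Use this inverse to write $v=v_1+v_2$, with $\|v_2\|_-\preceq\e$ and $\cD^*(\cN(w)+\cL v_1)=0$ in the interior. Then $\|v_1\|_l\preceq\sqrt\e$. The nonlinear remainder is quadratic, so the contraction principle gives $v_3$ with $\|v_3\|_l\preceq\e$ such that $w^*=w+v_1+v_3$ solves $\cD^*\cN(w^*)=0$ on a smaller domain.

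Interior regularity gives $|\nabla^jw^*|\lesssim d^{-j}$ at distance $d$ from the boundary of that domain, for $j\le K$. Also $\|\cN(w^*)\|_-\preceq\e$, and interpolation applies. Join $w^*$ to $w$ by a cutoff of width comparable to $\eta$. The result has $C^K$ norm at most $C\eta^{-K}\e^{-\theta}\le\e^{-\theta(1+\delta)}$.
\end{proof}

\begin{lemma}\label{smooth}
Let $k$ be a unitary map between two trivial bundles on the unit ball, whose connection matrices have $C^K$ norm at most $\e^{-3\theta}$. Suppose that $\|\nabla k\|_{L^p}\le\lambda$, with $p\in\{1,2\}$ and $\lambda\ge\e$. Then there is a smooth unitary $k'$ with $\|k-k'\|_{L^p}\lesssim\lambda$ and $\|\nabla k'\|_{C^2}\preceq\lambda$.
\end{lemma}
\begin{proof}
Let $k'$ be the radial parallel transport of $k(x_0)$. Averaging over $x_0$, as in the proof of the Poincar\'e inequality, we find an $x_0$ for which the first estimate holds. Then $\|\nabla k'\|_-\preceq\lambda$, and we interpolate.
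\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
On a ball of radius $\rho/16$ centered where $d_M\ge\rho/8$, the energy is at most $C(\e\rho^{-2}+\rho^n)\le C\rho^n$. So $S$ lies in $\{d_M<\rho/8\}$, and $|F|\le C$ outside this set.

\medskip\noindent{\em Step 1. The background.}
Solve $d^*d_\Gamma\xi=-d^*(\Gamma+a)$ in $H^1_0(B_R)$. Then $\|\xi\|_{H^1}\lesssim\sqrt\e$. For $v=a+d_\Gamma\xi$ we have
$$ \cN(\Gamma)+\cL v=\big([\cP F_\Gamma,\xi]-\cP(a\wedge a),\,0\big). $$
Since $\cP F_\Gamma=-\cP(d_\Gamma a+a\wedge a)$, interpolation gives $|\cP F_\Gamma|\preceq\sqrt\e$. So the right side is $\preceq\e$ in $L^1$, and Lemma \ref{correct} gives $\Gamma_1$. The interior estimate $\|w\|_{L^1}\preceq\|\cL w\|_{L^1}+\|w\|_-$, applied to $w=\Gamma+v-\Gamma_1$, gives $\|w\|_{L^1}\preceq\e$.

In the frame $\gamma e^\xi$ the connection matrix is $\Gamma+v+O(\min(1,|\xi|)(|a|+|d_\Gamma\xi|))$. Relative to this frame and $\Gamma_1$ we therefore have
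\begin{equation}\label{L1}
\|a\|_{L^1}\preceq\e,\qquad\|a\|_{L^2}\preceq\sqrt\e,\qquad|\cP f|\preceq\e.
\end{equation}
Viewed as a form with values in the adjoint bundle, $f$ has changed by $\preceq\sqrt\e$ in $L^2$. So the excess is still $\preceq\e$.

\medskip\noindent{\em Step 2. The submanifold.}
Use the flattening coordinates, and write $\Omega|_M=J(x)dx$. By (\ref{alg}),
\begin{equation}\label{dens}
|f|^2=J\,\hat T\wedge dx+O(|f||f'|+|y||f|^2+|a|^2+|f||\cP f|).
\end{equation}
The lower bound for the energy at $0\in S$ shows that $|J|\ge c$ somewhere, and hence everywhere. Orient $M$ so that $J>0$.

Insert a cutoff in $y$ at a distance comparable to $\eta$. Where its derivative is nonzero, $\hat T$ has mass $\preceq\e$. Push $\hat T\wedge dx$ and $y\,\hat T\wedge dx$ forward to measures $\mathsf q$ and $\mathsf v$ on the $x$-plane. Since $\hat T$ is closed, $\mathsf q$ has gradient of mass $\preceq\e$. So it is $\preceq\e$ from a constant $q$ in $L^1$, and $q\in[c,C]$ by (\ref{dens}). The mass of $\mathsf v$ is $\preceq\sqrt\e$.

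Let $\mathsf k$ be the homotopy operator of the contraction $y\mapsto ty$. An $m$-form $\Psi$ is the sum of the pullback of $\Psi|_M$ and $d\mathsf k\Psi+\mathsf kd\Psi$. The part of $\mathsf kd\Psi$ of $dy$-degree zero is $y^a(\iota_ad\Psi)|_M+O(|y|^2)$, and its other parts are $O(|y|)$. Hence, for $\Psi$ compactly supported in $x$,
$$ \Big|\hat T(\Psi)-q\int_M\Psi-\int_M\mathsf v^a\iota_ad\Psi\Big|\preceq\e\|\Psi\|_{C^2}. $$
Take $\Psi=\phi(x)\Psi_{pq}$. Then $|\hat T(\Psi)|\preceq\e\|\phi\|_{C^0}$, and we obtain $\|\cN(u)+\cL(\mathsf v/q)\|_-\preceq\e$. Lemma \ref{correct} gives $u_1$ with $\|\mathsf v-(u_1-u)\mathsf q\|_-\preceq\e$. Expanding $\phi$ to first order about the new graph and using (\ref{dens}), we obtain (3). The excess relative to $u_1$ is still $\preceq\e$.

\medskip\noindent{\em Step 3. The frame.}
Cover $\{d_M\ge\rho/2\}$ by balls of radius $c\rho$ with bounded overlap. Rescale each doubled ball and apply Lemma \ref{smooth}, with $p=1$, to the frame of Step 1. By (\ref{L1}) we may take $\lambda\preceq\e\rho^{1-n}$. On overlaps, the resulting smooth frames are close in $L^1$ and nearly parallel, and so they differ by $\preceq\lambda$ in rescaled $C^3$ norm. Patch them by a partition of unity and take the unitary part of the polar decomposition. We get $|a|+|f|\preceq\e\rho^{-n-1}$, which gives (2).

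Extend this frame to $d_M\le\rho$ by Lemma \ref{radial}, in Fermi coordinates. Outside the tube, the old and new frames differ by $\preceq\e$ in $L^1$, and hence by $\preceq\sqrt\e$ in $L^2$. Inside it, the radial derivative of their difference is bounded by the old $|a|$, so the same $L^2$ bound holds there. Thus $f$ again changes by $\preceq\sqrt\e$ in $L^2$. This preserves (3) and, by Lemma \ref{radial}, the bound on the excess.

\medskip\noindent{\em Step 4. The Gram measure.}
We now use Fermi coordinates. The metric is a product up to $O(\kappa_1|y|)$, and $|f^+|\lesssim|f'|+|y||f|+|\cP f|$. Call a term {\em negligible} if its integral is $\preceq\rho\e$ times the $C^2$ norm of the test object. The following are negligible:
\begin{itemize}
\item terms containing $d\chi$, by (2);
\item terms containing $\cP f$ or $\Omega_1|_{y=0}$, by (1);
\item terms bounded by $|y|(|f'|^2+|y|^2|f|^2)$.
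\end{itemize}
By (\ref{plane}), $|\iota_Yf|^2-\frac12|y|^2|f|^2$ is negligible. Modulo negligible terms, $|y|^2|f|^2$ and $|y||f||f'|$ push forward to at most $CH$ and $CI$. By Lemma \ref{radial}, $|a|^2$ pushes forward to at most $CH$, so $|\hat T-T_f|$ contributes at most $C\kappa_1H$. The multiple of $\vol_M$ added to $H$ does not disturb any of the inequalities in (4).

For (\ref{R1}), apply Stokes' formula to $|y|^2\iota_W\vol_M$. Its differential is $\iota_V(y\cdot dy\wedge\vol_M)$, where $V=(\dv W)Y-2W$. The form $f$ satisfies the instanton equation for the product metric and the form $\vol_M$, with error $O(|f'|+|f^+|)$. So (\ref{alg}) gives $2\langle\iota_Vf,\iota_Yf\rangle$ up to negligible terms. Replacing $W$ by $\hat W$ costs $C\kappa_1|W|H$.

For (\ref{R2}), use $\phi\,\iota_Y\Omega$. Its differential is
$$ -\iota_Y(d\phi\wedge\Omega)+\phi\textstyle\sum k\Omega_k+\phi\,y^ad\iota_a\Omega. $$
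The first term gives $2b(d\phi)$, and the second gives $2\phi\tr\sigma+O(\kappa_1|\phi|I)$. In the third, the part of $dy$-degree zero involves only $\Omega_1$, so it is $O(\kappa_1|y|^2)$ up to negligible terms. Its other parts are $O(\kappa_1|y|)$.

For (\ref{R3}), apply (\ref{alg}) with $V=\partial_j$ and $\xi=dx^i$. Up to the permitted errors, twice the integrand in (\ref{R3}) is
$$ \sum_kT_f\wedge\big((k-2)\,\partial_iW^i\,\Omega_k+2\,\partial_iW^j\,dx^i\wedge\iota_j\Omega_k\big). $$
The term $k=0$ vanishes identically. The term $k=1$ is $O(\kappa_1|\nabla W|I)$. At the same cost we may evaluate the remaining coefficients at $y=0$. For $k=2$ the form is then $2d\iota_W\Omega_2-2W^jd\iota_j\Omega_2$. Its second part is a sum of forms $dy^a\wedge dy^b\wedge\alpha(x)$, with $|\alpha|+|d\alpha|\lesssim\kappa_1(|W|+|\nabla W|)$. Modulo exact forms these equal $\pm y^ady^b\wedge d\alpha$, whose contribution is permitted. For $k\ge3$, a form $dy^I\wedge\alpha(x)$ equals $\pm\vartheta_I\wedge d\alpha$ modulo exact forms. This is negligible by (\ref{prim}).

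For (\ref{R4}), choose orthonormal coordinates with $e=dx^1$. The instanton equation expresses $f_{1a}$ through $dx^1\wedge dy^a\wedge\Omega\wedge f$. This involves only the $\iota_jf$ with $j\ne1$, and $\Omega_1$ multiplied by the vertical part of $f$. The components $f_{1j}$ are also bounded by the $\iota_jf$ with $j\neq1$.

This proves (4) and the first assertion of (5). For the second assertion, take the square of a cutoff function in (\ref{R2}) to bound $\tr\sigma$ by $H$. The additive errors are absorbed by the term $\e^{1+4\delta}\vol_M$.

\medskip\noindent{\em Step 5. Comparison.}
The mass of $H$ is $\preceq\e$, so we may assume $\tilde\cE\le\e^{1-\delta}$. Apply Lemma \ref{smooth}, with $p=2$, to the map between the two frames. A nearly parallel smooth map nearly intertwines the two background curvatures. Thus $\int|f-\tilde f|^2\preceq\e^{1-\delta}$.

Let $\tilde y$ be the normal Fermi coordinate of $\tilde M$, and put $w=\tilde y|_M$. By (3), $\int_M|w|^2\preceq\sqrt\e$, and hence $\|w\|_l\preceq\e^{1/4}$. In our tube we can therefore write $\tilde y=w+Oy+O(|y|^2)$, where the matrix $O$ is orthogonal up to an error $\preceq\e^{1/4}$. It follows that
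$$ |y|^2-|\tilde y|^2+2\langle w,Oy\rangle\preceq\rho|y|^2. $$
Multiply by $\phi|f|^2$ and integrate. The third term contributes $\preceq\e^{5/4}$ by (2) and (3). Replacing $f$ by $\tilde f$ in the second term costs $\preceq\rho\e^{1-\delta}$. This proves the second inequality in (6). The first follows by taking $\phi$ to be a cutoff function, since the errors are in fact $O(\e^{1+4\delta})$ in that case.
\end{proof}

\section{Frequency and unique continuation}

Consider the Gram measure of an improved model. Let $\varrho$ be the ambient distance from a point $p\in M$, restricted to $M$. Let $\varphi_r$ be a nonincreasing cutoff function of $\varrho/r$. We use either the fixed function $\varphi$ of Section 2, or a {\em sharp} cutoff which falls from $1$ to $0$ on $[1-\eta,1]$. Put $\zeta=r\partial_r\varphi_r$ and define
\begin{gather*}
\mathsf H=\int\varphi_rH,\qquad D=\int\varphi_r\tr\sigma,\qquad\sd=\int\zeta\tr\sigma,\\
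\sh=\int\zeta\frac{|\nabla\varrho|^2}{\varrho^2}H,\qquad\sfb=\int\zeta\frac{b(d\varrho)}\varrho,\qquad\sfs=\int\zeta\frac{\sigma(d\varrho,d\varrho)}{|\nabla\varrho|^2}.
\end{gather*}
The {\em frequency} and the {\em variance} are
\begin{equation}\label{var}
N=\frac\sfb\sh,\qquad\mathsf V=\frac\sfs\sh-N^2=\frac1\sh\int\zeta\,G\Big(-\frac{N|\nabla\varrho|}\varrho,\frac{d\varrho}{|\nabla\varrho|}\Big)\ge0.
\end{equation}

\begin{lemma}\label{freq}
For $r\ge\eta$ and $B_r(p)\subset B_{R-2\eta}$, we have $N\ge-\frac12$ and
$$ r(\log\sh)'=2N+m-2+O(\kappa_1r),\qquad rN'\ge\mathsf V-C\kappa_1r(N+1). $$
Moreover, let $t(r)=-\int_r^1e^{-C_0s}ds/s$, for a suitable constant $C_0$. There is a log-convex function $\mathfrak h$ such that, for $r\ge\sqrt\eta/10$,
$$ H(B_{r-\eta}(p))\lesssim\mathfrak h(t(r))\lesssim H(B_r(p)). $$
\end{lemma}
\begin{proof}
Put $\epsilon=\kappa_1r$. Since $\sh\ge c\e^{1+4\delta}r^{m-2}$, the additive errors in Proposition \ref{key}(4) are absorbed in what follows. The field $W_0=\varrho\nabla\var\!\!\!\!\phantom{}$-type radial field we need is $W_0=\varrho\nabla\varrho/|\nabla\varrho|^2$, whose derivative is the identity up to $O(\epsilon)$.

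Test (\ref{R1}) with $\varphi_rW_0$. This gives $\mathsf H\lesssim r^2(\sh+D)$, and so $\int\varphi_rI\lesssim r(\sh+D)$. Also $\int\zeta I\lesssim r(\sqrt{\sh\sd}+\sh)$. Now test (\ref{R1}) with $\zeta\nabla\varrho/\varrho$, test (\ref{R2}) with $\varphi_r$ and with $\zeta$, and test (\ref{R3}) with $\varphi_rW_0$. We obtain
\begin{align*}
r\sh'&=2\sfb+(m-2+O(\epsilon))\sh,\\
\sfb&=D+O(\epsilon(\sh+D)),\\
r\sfb'&=\sd+O(\epsilon(\sqrt{\sh\sd}+\sh)),\\
\sd&=2\sfs+(m-2)D+O(\epsilon(\sqrt{\sh\sd}+\sh+D)).
\end{align*}
Hence $N\ge-\frac12$, $D\le2\sfb+\sh$ and $\sd\lesssim\sfs+\sh+D$. Since $\sqrt{\sh\sfs}\le|\sfb|+\sh\sqrt{\mathsf V}$,
$$ r\sfb'\ge\big(2N^2+(m-2)N+\mathsf V-C\epsilon(N+1)\big)\sh. $$
This gives the differential inequalities.

Now take the sharp cutoff. The function $e^{C_0r}(N+1)$ is nondecreasing. Therefore $\log(r^2\sh)=g(t)+O(1)$, where $g'=2e^{C_0r}(N+1)+m-2$. So $g$ is convex, with $g'\ge1$. Extend $g$ to $t<t(\eta)$ with slope $1$. As $r\mathsf H'$ is comparable to $r^2\sh$, we may take $\mathfrak h(t)=\mathsf H(\eta)+\int_0^\infty e^{g(t-s)}ds$. This is a sum of log-convex functions.
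\end{proof}

\begin{proposition}\label{ucp}
Let $z\in S$ and $\Lambda>1$. Suppose that, for all large $k$, there is a model on the unit ball of the chart $(z,\Lambda^{-k})$ with size at most $\kappa_0/2$, bounded $C^K$ norms, and precision $\e_k$. If $k^{-1}\log\e_k\to-\infty$, then $z$ is regular.
\end{proposition}
\begin{proof}
Start with one of these models, with $k$ large, and work in its chart. Call its precision $e_0$, and put
$$ e_j=e_0^{(1+\delta)^j},\qquad L_j=-\log e_j,\qquad\eta_j=e_j^{\theta^3},\qquad R_0=1. $$
Given the $j$-th model, of precision $e_j$ on $B_{R_j}$, improve it by Proposition \ref{key}. Let $R_{j+1}\le R_j-\eta_j$ be the largest radius on which the new excess is at most $e_{j+1}$. The sizes remain below $\kappa_0$.

Let $0<s\le\theta^3/4$. Apply (6) and (5), comparing with one of the given models at a scale comparable to $\min(R_j,e_j^s)$. Its excess is at most $e_j^2$ for large $j$. If $s=\theta^3/4$, this holds for all $j$, provided that we started far enough along. We obtain $R_{j+1}\ge c\min(R_j,e_j^s)$. Hence $R_j\ge e_j^{\theta^3/4}$ for all $j$, so the construction continues, and $\log R_j=o(L_j)$.

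Put $\Delta_j=t(R_j)-t(R_{j+1})$, and suppose that $\Delta_j\ge C/L_j$. Take the function $\mathfrak h$ of the $j$-th improvement, with $p$ the point of $M$ nearest to $z$. By (6), applied to the models $j$ and $j+2$, and by (5),
\begin{align*}
\log\mathfrak h(t(R_j-4\eta_j))&\le-L_j+C,\\
\log\mathfrak h(t(R_{j+1}+2R_{j+1}/L_j))&\ge-L_{j+1}-C\log L_j,\\
\log\mathfrak h(t(R_{j+2}-4\eta_j))&\le-L_{j+2}+C.
\end{align*}
Here we used $(1+\delta)^2\le1+3\delta$ and the maximality of $R_{j+1}$. Convexity gives
$$ \frac{\Delta_j}{L_j}\le\Big(1+\frac{C\log L_j}{L_j}\Big)\frac{\Delta_{j+1}}{L_{j+1}}+\frac C{L_j^2}. $$
This inequality is trivial if $\Delta_j<C/L_j$. Since $L_j$ grows geometrically and $\Delta_j/L_j\to0$, iterating it gives $\Delta_j\le C/L_j$. Therefore $R_j$ has a positive limit.

On the limiting ball, $u_j$ and $\Gamma_j$ converge in $C^5$ to solutions of $\cN=0$, which are smooth by ellipticity. The frames subconverge, weakly in $W^{1,2}_{loc}$ and almost everywhere, to a frame in which $A$ equals the limit of the $\Gamma_j$. By (2), $S$ lies in the limiting graph. By (3), it fills this graph.
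\end{proof}

The next lemma is the source of the number six. We identify $G$ with a matrix of measures of order $m+1$.

\begin{lemma}\label{rank}
Given $C_1$, there is $c>0$ with the following property. Let $G=(H,b,\sigma)$ be a semidefinite matrix of measures on $B_1\subset\R^m$, with mass at most $C_1$ and $H(B_{1/2})\ge1/C_1$. Assume that

\smallskip\noindent
(a) $|\int H\dv W+2b(W)|\le c\|W\|_{C^2}$ for all compactly supported $W$;

\noindent
(b) $\sigma(e,e)\le C_1(\tr\sigma-\sigma(e,e))$, up to a measure of mass $c$, for each unit $e$;

\noindent
(c) $\int G(-N,x)\le c$ for some $N\in[\frac12,C_1]$.

\smallskip\noindent
Then the matrix $\int G$ has at least three eigenvalues greater than $c$.
\end{lemma}
\begin{proof}
Otherwise we find a weak limit with $H\ne0$ which satisfies (a)--(c) with $c=0$ and annihilates a fixed $(m-1)$-dimensional subspace of $\R^{m+1}$. For $x$ outside a hyperplane, the null vector $(-N,x)$ is not in this subspace. So the density of $G$ has rank at most one there, and (b) forces $\sigma=0$. Then $N^2H=\sigma(x,x)=0$ off the hyperplane. But (a) says that $H$ is a function of bounded variation, so $H=0$.
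\end{proof}

In the next two sections we decompose $\Sigma$ into countably many sets $Z$, each lying in a coordinate chart and having the following property.

\medskip\noindent
($*$) {\em There are a geometric sequence $r_k\to0$ and functions $c_k\ge0$ on $Z$, with $\sum_kc_k(q)<\infty$ for every $q$, such that for large $k$, each $p\in Z$ has a linear subspace $L$ of dimension $n-6$ with}
$$ \dist(q-q',L)^2\le r_k^2\,(c_k(q)+c_k(q'))\quad\text{for all }q,q'\in Z\cap B_{r_k}(p). $$
By countable decomposition, we may always assume that the constants and starting scales attached to the points of $Z$ are uniform.

\section{Points with power decay}

\begin{proposition}\label{fast}
The points $z\in\Sigma$ for which $h(z,t)=O(e^{-\alpha t})$, for some $\alpha>0$, form a countable union of sets with property ($*$).
\end{proposition}
\begin{proof}
Fix a large constant $\Lambda$. We construct models in the charts $(z,\Lambda^{-k})$, starting from Lemma \ref{planar} at a small scale. Given the $k$-th model, of size $\kappa_k$ and precision $\e_k$, improve it and let $H_k$ be the resulting measure. Restrict to $B_{1/\Lambda}$, rescale, and write $M$ as a graph over its tangent plane at the center. By Proposition \ref{key}(1),(2),(5), this gives the next model, with bounded $C^K$ norms and
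$$ \e_{k+1}=C\Lambda^{m+2}H_k(B_{2/\Lambda}),\qquad\kappa_{k+1}\le\tfrac12\kappa_k+\e_k^\delta. $$
From now on constants may depend on $\Lambda$. Comparison with the planar model by (6) shows that $\e_k$ tends to zero exponentially, and therefore so does $\kappa_k$. Let $\epsilon_k$ denote various exponentially decaying sequences.

Let $N_k(z,s)$ be the frequency of the $k$-th improvement at radius $s$. It is taken with the fixed cutoff and centered at the point of $M$ nearest to $z$. Put $n_k(z)=N_k(z,4/\Lambda)$.

Since $z$ is not regular, Proposition \ref{ucp} gives a constant $c(z)>0$ and arbitrarily large $k$ with $\e_{k+1}\ge c(z)\e_k$. As $H_k(B_{1/2})\lesssim\e_k$ by (6), Lemma \ref{freq} bounds $n_k$ for such $k$. It also shows that $H_k(B_s)$ is comparable to $\e_k$ for $\Lambda^{-3}\le s\le1/2$.

Suppose two improved models have comparable precisions. The second inequality of (6), used in both directions, shows that their measures $H$ agree on a common ball up to a relative error $O(\e^\delta)$ in $(C^l)^*$. By the first formula of Lemma \ref{freq}, $N$ is determined up to $O(\kappa_1)$ by the integrals of $H$ against smooth functions. So the two frequencies agree up to $\epsilon_k$ wherever the heights $\sh$ are comparable to the precision. In particular,
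$$ n_{k+1}=N_k(z,4/\Lambda^2)+O(\epsilon_k)\le n_k+\epsilon_k. $$
Also $H_{k+1}(B_{2/\Lambda})$ is comparable to $H_k(B_{2/\Lambda^2})$, and hence to $\e_{k+1}$, with constants depending only on the bound for $n_k$. Starting from a large $k$, the argument therefore continues for all later $k$. We conclude that $n_k$ is bounded and $\sum|n_k-n_{k+1}|<\infty$. Its limit is at least $1$, since otherwise $\e_k$ would grow exponentially. Put
$$ c_k(z)=C(|n_k(z)-n_{k+1}(z)|+\epsilon_k). $$

Let $Z$ be a set on which these estimates are uniform and $c_k\to0$ uniformly. Let $p\in Z$, and let $q\in Z$ lie in $B_{1/(4\Lambda)}$ in the chart $(p,\Lambda^{-k})$. By (6), $\e_k(q)$ and $\e_k(p)$ are comparable. So we may compute $n_k(q)$ and $n_{k+1}(q)$ from the improved model of $p$, with error $\epsilon_k$. By Lemma \ref{freq}, at some radius in $[2/\Lambda,4/\Lambda]$ the variance about $q$ is at most $Cc_k(q)$.

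The graph is flat up to $\epsilon_k$, and $\zeta/\varrho^2$ is bounded below on $B_{1/\Lambda}$. Write $x_q$ for the projection of $q$ to the $x$-plane. Then (\ref{var}) gives
$$ \int_{B_{1/\Lambda}}G(-N_q,\,x-x_q)\lesssim\e_k(p)\,c_k(q) $$
for some bounded $N_q\ge\frac12$. The case $q=p$, together with (\ref{R1}) and (\ref{R4}), lets us apply Lemma \ref{rank} to $G/\e_k(p)$ after rescaling.

Subtract the estimates for $q$ and $q'$. The vector $(N_q-N_{q'},x_q-x_{q'})$ then has squared distance at most $C(c_k(q)+c_k(q'))$ from the span of the lowest $m-2$ eigenvectors of $\int G$. Project this span to $\R^m$. The vertical coordinates of $q$ and $q'$ are $O(\epsilon_k)$, so ($*$) follows with $r_k=c\Lambda^{-k}$.
\end{proof}

\section{Points without power decay}

We now consider $z\in\Sigma$ such that $h(z,t)e^{\alpha t}$ is unbounded for every $\alpha>0$. Here the errors of Section 5 need not be summable. We shall pay for them with the drop in the energy density. We usually omit $z$, and work in the chart $(z,e^{-t})$. The exponents $\theta\ll\varsigma\ll\delta$ may depend on $z$.

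\begin{lemma}\label{flat}
Suppose that $h=h(t)$ is small and that
\begin{equation}\label{past}
e^{-t}\le h^2,\qquad h(t-j)\le e^{j/10}h\quad(0\le j\le t).
\end{equation}
Then there is an affine plane $P^*$, with normal coordinate $y$, such that on $B_{100}$:

\smallskip\noindent
(1) Off the tube $|y|\le h^\delta$, there is a smooth frame with $|A^\gamma|+|F|\le h^{1/2+\varsigma}$.

\noindent
(2) $|\int\phi|F|^2|\le h^{1/2+\varsigma}\|\phi\|_l$ for compactly supported $\phi$ vanishing on $P^*$.

\noindent
(3) $\int|y|^2|F|^2+|F'|^2\lesssim h$. If $q\in S\cap B_1$, $|s-t|\le3$ and $h(q,s)\lesssim h$, then a plane realizing $h(q,s)$ lies within $C\sqrt h$ of $P^*$ and is parallel to it up to $O(h^{1/2+\varsigma/2})$.

\noindent
(4) For $P^*$ we have $|\Omega_1|\le h^{1/2+\varsigma}$ and $|\Omega(P^*)-1|\le h^{1+\varsigma}$.
\end{lemma}
\begin{proof}
Go up in scale by the factor $h^{-2\varsigma}$. By (\ref{past}) and Lemma \ref{planar}, there is a planar model of precision $\e=Ch^{1-\varsigma/5}$ at that scale. Its improvement has $\|u_1\|_l+\|\Gamma_1\|_l\preceq\sqrt\e$. Let $P^*$ be the tangent plane of the graph at its center. On returning to our scale, both $\Gamma_1$ and the distance from the graph to $P^*$ gain a factor $h^{2\varsigma}$. So (1) and (2) follow from Proposition \ref{key}(2),(3), and they hold on any fixed ball. Proposition \ref{key}(3) also shows that $|F|^2$ is within $h^{1/4}$, in $(C^l)^*$, of a positive multiple of the volume of $P^*$.

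A plane of height $O(h)$ is therefore the graph over $P^*$ of a small affine map $\ell=\xi+Ex$. Here $x$ is measured from the center of the radial weight. Up to a factor $1+O(|E|^2)$, its height is
$$ \tfrac12\int\psi|y|^2|F|^2+c_1|\xi|^2+c_2|E|^2+O(h^{1/4}|\ell|^2+h^{1/2+\varsigma}|\ell|), $$
with $c_1,c_2>0$. This shows that $|\ell|^2$ and the first term are $O(h)$. Comparing a minimizing plane with the parallel to $P^*$ through $q$ gives $|E|^2\lesssim h^{1+\varsigma}$. The same argument at time $t-6$ bounds $\int_{B_{200}}|y|^2|F|^2$, and $F'$ is estimated as in Lemma \ref{planar}.

By Proposition \ref{key}(1), $|\Omega_1|\preceq\e$ for $P^*$. This is the gradient at $P^*$ of $\Omega(z)$, regarded as a real analytic function on the Grassmannian. The vertical part of the instanton equation gives $(1-\Omega(P^*))F^-=O(|F'|+e^{-t}|F|)$, so $\Omega(P^*)$ is close to $1$. The \L ojasiewicz inequality \cite{L} now gives $|\Omega(P^*)-1|\lesssim|\Omega_1|^{1+c}$ for some $c>0$. This implies (4) if $\varsigma$ and $\theta$ are small.
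\end{proof}

Put $\Theta(t)=\int\varphi|F|^2$. By (\ref{stokes}) with $V=\bx$, we have $\dot\Theta=-2\int\psi|\iota_\bx F|^2+O(e^{-t})$. Hence, for a suitable $C$,
$$ w(t)=\Theta(t)-\Theta(\infty)+Ce^{-t} $$
is positive and decreases to zero, and $d:=-\dot w=2\int\psi|\iota_\bx F|^2+O(e^{-t})$, with a nonnegative error. Put $\nu=w/h$. With $Y$ the normal field of a minimizing plane $P$, put
$$ \mathsf V=\frac1h\int\psi|\iota_{\bx+\nu Y}F|^2. $$

\begin{lemma}\label{weiss}
Let $\varsigma'=\varsigma/2$. At almost every large time at which $h$ is small and (\ref{past}) holds,
$$ \dot h=-2w+O(h^{1+\varsigma'}). $$
If also $\nu\le1$, then
$$ d/h=2\mathsf V+2\nu^2+O(h^{\varsigma'}),\qquad\dot\nu=-2\mathsf V+O(h^{\varsigma'}). $$
\end{lemma}
\begin{proof}
Use the splitting defined by $P$, and write $\simeq$ for equality up to $O(h^{1+\varsigma'})$. By Lemma \ref{flat}, the region $|y|\ge2h^\delta$ may be ignored, and so may the terms $|y|(|F'|^2+|y|^2|F|^2)$. Thus $\int\psi|\iota_YF|^2\simeq h$. Put $m_1=-\int\psi\langle\iota_\bx F,\iota_YF\rangle$.

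At almost every time $\dot h=\dot h_P$. Taking $V=\bx$ and $\phi=\frac12\psi|y|^2$ in (\ref{stokes}) gives $\dot h\simeq-2m_1$. Taking $V=Y$ and $\phi=\varphi$ gives
$$ \int\varphi\,T_F\wedge\textstyle\sum k\Omega_k\simeq2h+2m_1. $$
The term $k=1$ is $\simeq0$ by Lemma \ref{flat}(3),(4). The terms $k\ge3$ are $\simeq0$ by Stokes' formula and (\ref{prim}). Hence $\int\varphi\,T_F\wedge\Omega_2\simeq h+m_1$.

Next, $\Omega(P)\simeq1$, and $\varphi=\varphi(x,0)-\frac12\psi|y|^2+O(|y|^4)$. For each smooth connection $A_j$, the integral of $\tr F_{A_j}^2$ over a normal disc equals the Chern-Simons integral over its boundary, modulo $8\pi^2\mathbb Z$. By Lemma \ref{flat}(1), the limit of this boundary term is $\simeq0$. So, for some integer $Q$,
$$ \int\varphi\,T_F\wedge\Omega_0\simeq8\pi^2Q\int_P\varphi-h. $$
Adding the terms gives $\Theta(t)\simeq8\pi^2Q\int_P\varphi+m_1$.

Now $m_1=O(h)$, the function $\Theta$ converges, and the possible values of $8\pi^2Q\int_P\varphi$ form a discrete set. If $\Theta(\infty)$ is not in this set, then the hypotheses fail for large $t$ and small $h$. Otherwise the first term equals $\Theta(\infty)$. Thus $w\simeq m_1$, and the three formulas follow.
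\end{proof}

Call a time {\em slow} if $\nu\le w^{\varsigma'/8}$, and {\em fast} otherwise. Define $c(t)=d/h$ at slow times, and $c(t)=\mathsf V+h^{\varsigma'}$ at fast times.

\begin{lemma}\label{charge}
Condition (\ref{past}) holds for all large $t$, we have $h\ge e^{-t/10}$ and $\nu\to0$, and $\int^\infty c(t)\,dt<\infty$.
\end{lemma}
\begin{proof}
Put $\alpha=1/100$ and $\beta=\varsigma'/8$. Choose $h_*$ so that Lemma \ref{weiss} applies when $h\le h_*$, with errors $O(h^{\varsigma'})$ at most $\alpha$. At large times with $h\ge h_*$, both $\nu$ and $|\dot h|/h$ are small, because $w\to0$ and, by (\ref{stokes}), $|\dot h|\lesssim w(t-1)^{1/2}$.

Since $he^{\alpha t}$ is unbounded, there are arbitrarily large $t_0$ at which it attains its running maximum and has positive derivative. At such a time (\ref{past}) holds, and $\nu\le\alpha$. As long as $\nu\le2\alpha$ afterwards, we have $\dot h\ge-h/10$. So $he^{t/10}$ increases, and (\ref{past}) persists.

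Consider such an interval. At a fast time, $h<w^{1-\beta}$ is small and $\nu\ge h^{2\beta}$. Therefore $h^{\varsigma'}\le\nu^2h^{4\beta}$. Lemma \ref{weiss} gives $d/h\ge\nu^2$, that is, $d/w\ge\nu$. Hence
$$ h^{\varsigma'}\le w^{\beta-1}d\ \text{ at fast times},\qquad d/h\le w^{\beta-1}d\ \text{ at slow times}. $$
The integral of $w^{\beta-1}d$ is at most $w(t_0)^\beta/\beta$. By Lemma \ref{weiss}, the function
$$ \max(\nu,w^\beta)+Cw^\beta $$
is nonincreasing, with derivative at most $-2\mathsf V$ at almost every fast time. If $t_0$ is large, $\nu$ therefore never reaches $2\alpha$, and $c$ is integrable. Finally $\nu$ has a limit. This limit is zero, since otherwise $h$ would decay exponentially.
\end{proof}

\begin{proposition}\label{slow}
The points of $\Sigma$ without power decay form a countable union of sets with property ($*$).
\end{proposition}
\begin{proof}
Let $Z$ be a set on which the exponents and conclusions above are uniform, including the convergence of $w$ and $\nu$ to zero. Put
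$$ c_k(q)=C\int_{k-2}^{k-1}c(q,t)\,dt+e^{-k/2}. $$
Fix $p\in Z$, work in the chart $(p,e^{-k})$, and write $h=h(p,k)$. Let $q\in Z\cap B_{1/10}$. Changes of normal coordinates produce errors $O(e^{-k})$, which are harmless because $h\ge e^{-k/10}$.

By (\ref{past}), the values of $h(q,\cdot)$ at nearby times are comparable. Since $\nu\to0$,
\begin{equation}\label{conical}
\int_{B_{10}}|\iota_{\bx-q}F|^2=o(h(q,k)).
\end{equation}
Let $y$ be normal to a minimizing plane of $p$, and let $\chi$ be a cutoff. Apply (\ref{stokes}) with $V=\bx-q$ and $\phi=\chi y^a$. This gives $|y(q)|^2\lesssim h+o(h(q,k))$, and hence $h(q,k)\lesssim h$.

Choose $t_q\in[k-2,k-1]$ with $c(q,t_q)\le c_k(q)$. The weight $\psi$ belonging to $(q,t_q)$ is bounded below on $B_2$. So if $t_q$ is slow,
\begin{equation}\label{slowq}
\int_{B_2}|\iota_{\bx-q}F|^2\lesssim h\,c_k(q).
\end{equation}

\medskip\noindent{\em Case 1: $h$ is below a small fixed threshold.}
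Take $P^*$ from Lemma \ref{flat} at $p$, with normal field $Y$. Define a quadratic form on $\R^{n+1}$ by
$$ \mathcal Q(v,\lambda)=\int_{B_2}|\iota_{v+\lambda Y}F|^2. $$
If $t_q$ is fast, Lemma \ref{flat}(3) shows that the normal field of the minimizing plane of $q$ is $Y-y(q)+O(h^{1/2+\varsigma/2})$. We are allowed the error $h^{\varsigma'}\lesssim c_k(q)$ at a fast time. So, in both the fast and the slow case, there are $\tilde q\in\R^n$ and $\lambda_q\in\R$ with
\begin{equation}\label{both}
|\tilde q-q|^2\lesssim c_k(q),\qquad\int_{B_2}|\iota_{\bx-\tilde q+\lambda_qY}F|^2\lesssim h\,c_k(q).
\end{equation}
In the slow case $\tilde q=q$ and $\lambda_q=0$. In the fast case $\lambda_q=\nu(q,t_q)$ and $\tilde q=q+\lambda_qy(q)$.

We claim that $\mathcal Q$ has at least seven eigenvalues greater than $ch$. In this argument $o(h)$ means a multiple of $h$ which is small if the threshold is small and $k$ is large. Let $(v,\lambda)$ be a unit vector. Apply (\ref{stokes}) with $V=v+\lambda Y$ and $\phi=\chi y^a$. By Lemma \ref{flat}(2),(3), the normal part of $v$ satisfies
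$$ |v^\perp|^2\lesssim\mathcal Q(v,\lambda)+o(h). $$
The same argument with $V=\bx$, together with (\ref{conical}), gives $|y(p)|^2=o(h)$.

Let $G$ be the Gram measure of $F$ relative to $P^*$, over the unit disc, with no volume term added. Its mass is $O(h)$. Also $H(B_{1/2})\ge ch$, because $h(p,k+1)\ge ch$ and $|y(p)|^2=o(h)$. By Lemma \ref{flat}, the proofs of (\ref{R1}) and (\ref{R4}) apply with $\Gamma=0$ and errors $o(h)$. Finally $\int G(-1,x)=o(h)$ by (\ref{conical}). So Lemma \ref{rank} applies to $G/h$. Since
$$ \int G(-\lambda,v^\top)+|v^\perp|^2\lesssim\mathcal Q(v,\lambda)+o(h), $$
the claim follows: three eigenvalues come from $G$ and four from the normal directions.

By (\ref{both}), $\mathcal Q(\tilde q'-\tilde q,\lambda_q-\lambda_{q'})\lesssim h(c_k(q)+c_k(q'))$. We take for $L$ an $(n-6)$-plane containing the projection to $\R^n$ of the lowest $n-6$ eigenvectors of $\mathcal Q$.

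\medskip\noindent{\em Case 2: $h$ is above the threshold.}
For large $k$ all the times $t_q$ are slow, so (\ref{slowq}) holds. It suffices to show that $v\mapsto\int_{B_2}|\iota_vF|^2$ has six eigenvalues bounded below.

If not, a weak limit has constant coefficients and satisfies $\iota_\bx F=0$ and $\iota_vF=0$ for all $v$ in an $(m-1)$-plane $U$. Then $F$ is a form on $U^\perp=\R^5$ with $F=-*(\xi\wedge F)$, where $\xi$ is a constant $1$-form. Unless $F=0$, we have $\xi\ne0$ and $\iota_{\xi^\sharp}F=0$, and $F$ is anti-self-dual on the $4$-plane orthogonal to $P=U+\R\xi^\sharp$. By (\ref{plane}), $\iota_\bx F=0$ forces $F$ to be supported on $P$. Thus $h\to0$ along the sequence, a contradiction.

\medskip
In both cases ($*$) holds with $r_k=ce^{-k}$.
\end{proof}

\section{Rectifiability theorems}

Put $d=n-6$. For a measure $\mu$, let
$$ \beta_\mu(x,s)^2=\inf_Ls^{-d-2}\int_{B_s(x)}\dist(\cdot,L)^2d\mu, $$
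the infimum being over affine $d$-planes. We use the Reifenberg theorems of Naber and Valtorta \cite[Theorems 3.3 and 3.4]{NV}. There are $\delta_0,D_0>0$, depending only on $n$, with the following property. Let $\mu$ be either $\sum s_j^d\delta_{x_j}$ for disjoint balls $B_{s_j}(x_j)\subset B_2$, or the restriction of $\cH^d$ to a measurable set. Suppose that
\begin{equation}\label{reif}
\int_{B_r(x)}\int_0^r\beta_\mu(y,s)^2\,\frac{ds}s\,d\mu(y)\le\delta_0r^d\qquad\text{for all }B_r(x)\subset B_2.
\end{equation}
Then $\mu(B_1)\le D_0$. In the second case, the part of the set in $B_1$ is $d$-rectifiable.

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{fast} and \ref{slow}, it suffices to treat a bounded set $Z$ with property ($*$). Decomposing further, we may assume that $\sum_{k\ge k_0}c_k\le\delta_1$ on $Z$, with $\delta_1$ as small as we wish.

Take the closure of $\{(q,(c_k(q))_{k\ge k_0})\}$ in $\R^n\times[0,\delta_1]^{\mathbb N}$, and choose a Borel section over $\bar Z$. Property ($*$) persists after halving $r_k$ and multiplying $c_k$ by four. So we may assume that $Z$ is compact and the $c_k$ are Borel. If $d=0$, then ($*$) shows directly that $Z$ is finite.

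Let $d\ge1$, and let $\mu$ be a finite measure on $Z$. In ($*$), choose $q'$ so that $c_k(q')$ is at most its average over the ball. This gives
$$ \beta_\mu(p,r_k)^2\le2r_k^{-d}\int_{B_{r_k}(p)}c_k\,d\mu. $$
Suppose that $\mu(B_s(x))\lesssim s^d$ at all scales $s\le Cr$ at which $\beta_\mu$ can be nonzero. Then Fubini's theorem bounds the left side of (\ref{reif}) by $C\delta_1r^d$.

Apply this first to $\mu=\sum s_0^d\delta_{x_j}$, where the $x_j\in Z$ are $2s_0$-separated. Here $\beta_\mu=0$ below the scale $s_0$. Assume that $\mu(B_s(x))\le D_0s^d$ for all $x$ and all $s_0\le s\le r$. By covering, a bound with a larger constant holds up to scale $Cr$. If $\delta_1$ is small, the discrete theorem then extends the bound with constant $D_0$ to scale $2r$. By induction it holds up to a scale independent of $s_0$.

Letting $s_0\to0$, we get $\cH^d(Z\cap B_r(x))\lesssim r^d$ for all small $r$. The same computation now verifies (\ref{reif}) for the restriction of $\cH^d$ to $Z$. Hence $Z$ is rectifiable.
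\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
With suitable signs, the three equations are the $\Omega$-instanton equations for the Cayley $4$-form, the associative $3$-form, and the fundamental $2$-form, respectively \cite{T}. Theorem \ref{main} does not require these forms to be closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vortex}]
The dimensional reduction of Garc\'{\i}a-Prada \cite{G}, reviewed in \cite[\S2]{TY}, associates to a coupled vortex an $SU(2)$-invariant connection on $M\times\mathbb{CP}^1$. Its curvature has type $(1,1)$ and constant central contraction, and its energy density is the Yang-Mills-Higgs density plus a constant. This computation is pointwise, and uses neither the integrability of $J$ nor $d\omega=0$.

The trace of the curvature is a closed $(1,1)$-form with constant contraction. It therefore solves a linear elliptic system, and subconverges smoothly. After twisting locally by a line bundle to remove it, we have $\Omega$-instantons, where $\Omega$ is the normalized power of the fundamental form of degree $\dim_\R M-2$.

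The sets $S$ and $\Sigma$ are $SU(2)$-invariant, so $S=S'\times\mathbb{CP}^1$ and $\Sigma=\Sigma'\times\mathbb{CP}^1$. Off $S'$ the curvatures and Higgs fields are locally bounded, and the triples subconverge as in \cite[\S4]{TY}. The group acts on the limit by parallel bundle maps, and these extend across a submanifold of codimension four. So the smooth extension off $\Sigma$ is invariant, and is again given by a coupled vortex. By Theorem \ref{main} and the slicing theorem \cite[3.2.22]{F}, $\Sigma'$ is countably $(\dim_\R M-6)$-rectifiable.
\end{proof}

\noindent{\bf Remark.} The approximating sequence was used only for three facts: $T_F$ is closed, the density bounds and $\e$-regularity hold, and the charge of a normal disc is integral. For an admissible instanton in the sense of \cite{TY}, almost every normal disc misses the singular set. Thus Theorem \ref{main} also holds for admissible instantons whose Chern-Weil current is closed and to which the removable singularity theorem of \cite{TT} applies.

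\begin{thebibliography}{DMSV}
\bibitem[A]{A} F. Almgren, {\em Almgren's big regularity paper}, World Scientific, 2000.
\bibitem[BS]{BS} S. Bando and Y.-T. Siu, Stable sheaves and Einstein-Hermitian metrics, in {\em Geometry and analysis on complex manifolds}, World Scientific, 1994, 39--50.
\bibitem[BDF]{BDF} C. Brena, C. De Lellis and F. Franceschini, $C^\infty$ rectifiability of stationary varifolds, preprint, 2025.
\bibitem[CW]{CW} X. Chen and R. Wentworth, Compactness for $\Omega$-Yang-Mills connections, Calc. Var. PDE 61 (2022), no. 58.
\bibitem[DMSV]{DMSV} C. De Lellis, A. Marchese, E. Spadaro and D. Valtorta, Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps, Comment. Math. Helv. 93 (2018), 737--779.
\bibitem[DMS]{DMS} C. De Lellis, P. Minter and A. Skorobogatova, The fine structure of the singular set of area-minimizing integral currents III, preprint, 2023.
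\bibitem[DS]{DS} C. De Lellis and E. Spadaro, Regularity of area minimizing currents III: blow-up, Ann. of Math. 183 (2016), 577--617.
\bibitem[DT]{DT} S. Donaldson and R. Thomas, Gauge theory in higher dimensions, in {\em The geometric universe}, Oxford, 1998, 31--47.
\bibitem[F]{F} H. Federer, {\em Geometric measure theory}, Springer, 1969.
\bibitem[G]{G} O. Garc\'{\i}a-Prada, Dimensional reduction of stable bundles, vortices and stable pairs, Internat. J. Math. 5 (1994), 1--52.
\bibitem[GL]{GL} N. Garofalo and F.-H. Lin, Unique continuation for elliptic operators: a geometric-variational approach, Comm. Pure Appl. Math. 40 (1987), 347--366.
\bibitem[JLY]{JLY} W. Jiang, C. Li and W. Yu, Prescribed singular sets for stationary harmonic maps, arXiv:2609.21443.
\bibitem[KW]{KW} B. Krummel and N. Wickramasekera, Analysis of singularities of area minimizing currents, Parts I and II, preprints, 2023; Part IV, arXiv:2611.40208.
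\bibitem[L]{L} S. \L ojasiewicz, {\em Ensembles semi-analytiques}, IHES notes, 1965.
\bibitem[NV]{NV} A. Naber and D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, Ann. of Math. 185 (2017), 131--227.
\bibitem[Na]{Na} H. Nakajima, Compactness of the moduli space of Yang-Mills connections in higher dimensions, J. Math. Soc. Japan 40 (1988), 383--392.
\bibitem[O]{O} OpenAI, A codimension-one bound for the singular set of a stationary integral varifold, preprint, 2026.
\bibitem[R]{R} T. Rivi\`ere, The variations of Yang-Mills Lagrangian, arXiv:1506.04554.
\bibitem[TT]{TT} T. Tao and G. Tian, A singularity removal theorem for Yang-Mills fields in higher dimensions, J. Amer. Math. Soc. 17 (2004), 557--593.
\bibitem[T]{T} G. Tian, Gauge theory and calibrated geometry, I, Ann. of Math. 151 (2000), 193--268.
\bibitem[TY]{TY} G. Tian and B. Yang, Compactification of the moduli spaces of vortices and coupled vortices, arXiv:math/0203078.
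\bibitem[U1]{U1} K. Uhlenbeck, Removable singularities in Yang-Mills fields, Comm. Math. Phys. 83 (1982), 11--29.
\bibitem[U2]{U2} K. Uhlenbeck, Connections with $L^p$ bounds on curvature, Comm. Math. Phys. 83 (1982), 31--42.
\bibitem[W]{W} G. Weiss, A homogeneity improvement approach to the obstacle problem, Invent. Math. 138 (1999), 23--50.
\end{thebibliography}

\end{document}
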